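\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\re}{\mathbb R}
\newcommand{\zi}{\z_{p^\infty}}
\newcommand{\p}{\dim_{\z[\frac{1}{p}]}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\black}{\blacksquare}

\begin{document}

\title{\bf Free $p$-adic actions raising dimension by two\\ and the dimension types of orbit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how a free action of the $p$-adic integers $A_p$ can change the covering and cohomological dimensions of a compactum when the orbit space is finite dimensional. The key step is
\\
{\bf Theorem (A).} For every $n\geq1$ there is a free action of $A_p$ on an $n$-dimensional compactum with an $(n+2)$-dimensional orbit space. $\black$

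This settles a problem left open by the examples of Raymond and Williams, and for $n=1$ it disproves a conjecture of Levin. It leads to
\\
{\bf Theorem (B).} Yang's relations are the only restrictions on the dimension types of $X$ and $X/A_p$ for free actions with finite dimensional orbit spaces. $\black$
\\
{\bf Theorem (C).} Fix the dimension type of a compactum $Y$ with $\p Y<\dim Y=m<\infty$, and let $\rho(Y)$ be the least dimension of a free $A_p$-compactum with orbit space $Y$. Among the compacta of this type, $\rho=m-1$ always occurs, $\rho=m$ occurs exactly when $\dim_\q Y\geq2$, and $\rho=m-2$ occurs exactly when $\dim_\q Y=\p Y=m-2$ and $\dim_{\z_p}Y=m-1$. There are no other values. $\black$

We also obtain the optimal form of Levin's reduction theorem.
\\
{\bf Theorem (D).} If an action of $A_p$ on a finite dimensional compactum has an infinite dimensional orbit space, then its restriction to some $1$-dimensional invariant compactum is free and has an infinite dimensional orbit space. $\black$
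\end{abstract}

\section{Introduction}

Actions of the group $A_p$ of $p$-adic integers entered dimension theory through the Hilbert--Smith conjecture, according to which $A_p$ has no effective action on a connected manifold. (A proof in all dimensions was recently announced in \cite{hs}.) By a theorem of Yang \cite{yang}, such an action would raise the integral cohomological dimension by two. On general compacta (compact metric spaces) a rise by two does occur. For $n\geq2$, Raymond and Williams \cite{rw} built an action on an $n$-dimensional compactum with an $(n+2)$-dimensional orbit space, and Levin \cite{levin-two} characterized the orbit spaces of all such actions. These constructions use non-free actions. Whether a free action can raise dimension by two is listed in \cite{levin} as a problem that had been open for more than fifty years.

We write $\dim_G$ for cohomological dimension with coefficients in $G$. The Bockstein basis $\sigma$ consists of $\q$ and, for all primes $q$, the cyclic groups $\z_q$, their direct limit analogues $\z_{q^\infty}=\z[\frac1q]/\z$, and the localizations $\z_{(q)}$. Put $d_Y(G)=\dim_GY$ for $G\in\sigma$. By a {\em dimension type} we mean the function $d_Y$ of a finite dimensional compactum $Y$ of positive dimension. It determines $\dim Y$ and all the cohomological dimensions of $Y$.

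If $A_p$ acts freely on a compactum $X$ and $Y=X/A_p$, then {\em Yang's relations} hold:
\begin{enumerate}[label=(Y\arabic*)]
\item $d_X(G)\leq d_Y(G)$ for all $G\in\sigma$, with equality if $G\neq\z_p,\zi,\z_{(p)}$;
\item $d_Y(G)\leq d_X(G)+1$ for $G=\z_p$ and $G=\zi$.
\end{enumerate}
The inequality in (Y1) holds because the orbit map is light, that is, has $0$-dimensional fibers. The equality follows from the transfer for the finite coverings $X/p^kA_p\to Y$. For (Y2) see \cite{yang} and \cite[Section 1]{levin}. These relations give $\p Y=\p X$ and $\dim_\z Y\leq\dim_\z X+2$.

Following \cite{levin}, we say in this situation that $Y$ is {\em $p$-resolvable} by $X$. Let $\rho(Y)$ be the least dimension of such an $X$. Taking $X=Y\times A_p$ shows that $\rho(Y)\leq\dim Y$. Our starting point is the following.

\begin{theorem}[Levin \cite{levin}]\label{levin}\mbox{}
\begin{enumerate}[label=(\alph*)]
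\item If an action of $A_p$ on a finite dimensional compactum has an infinite dimensional orbit space, then its restriction to some invariant compactum is free and has an infinite dimensional orbit space $Y'$ with $\p Y'=1$.
\item Let $\p Y=1$ and $2\leq\dim Y=m<\infty$. Then $\rho(Y)\leq m-1$, with equality if $m\geq4$.
\item Some compactum $Y$ with $\dim Y=3$, $\p Y=1$ and $\dim_{\z_p}Y=2$ has $\rho(Y)>1$.
\end{enumerate}
\end{theorem}

Levin conjectured that a compactum with $\p Y=1$ and $\dim Y\geq n+2$ is never $p$-resolvable by an $n$-dimensional compactum. By (b), the only finite dimensional case left was $n=1$, $\dim Y=3$. We show that the conjecture fails there.

\begin{theorem}\label{two}
For every prime $p$ and every $n\geq1$ there is a free action of $A_p$ on an $n$-dimensional compactum $X$ with $\dim X/A_p=n+2$.
\end{theorem}

For $n=1$ the orbit space has $\p=1$ by (Y1), so it is a counterexample. This case also answers the first question of \cite[Problem 5.3]{levin-two} and the first two questions in \cite[Section 3]{levin-abelian}. More generally, everything that Yang's relations allow does occur.

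\begin{theorem}\label{types}
Let $D$ and $E$ be dimension types. There is a free action of $A_p$ on a compactum $X$ with a finite dimensional orbit space $Y$ such that $d_X=D$ and $d_Y=E$ if and only if the pair $(D,E)$ satisfies {\rm (Y1)} and {\rm (Y2)}.
\end{theorem}

The next theorem extends Theorem \ref{levin}(b) to all finite dimensional compacta. It says exactly what the cohomological dimensions of $Y$ reveal about $\rho(Y)$.

\begin{theorem}\label{rho}
Let $E$ be a dimension type, and let $m$ and $m_0$ be the values of $\dim$ and $\p$ on finite dimensional compacta of type $E$. Let $R$ be the set of values of $\rho$ on these compacta. If $m_0=m$ then $R=\{m\}$. If $m_0<m$ then $R\subset\{m-2,m-1,m\}$ and
\begin{enumerate}[label=(\roman*)]
\item $m-2\in R$ if and only if $E(\q)=m_0=m-2$ and $E(\z_p)=m-1$;
\item $m-1\in R$;
\item $m\in R$ if and only if $E(\q)\geq2$.
\end{enumerate}
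\end{theorem}

Thus the bound $\rho(Y)\leq m-1$ holds as soon as $\dim_\q Y=1$ and $\p Y<m$, and no weaker condition on the dimension type implies it.

Finally, we give Theorem \ref{levin}(a) its best possible form.

\begin{theorem}\label{invariant}
Let $A_p$ act on a finite dimensional compactum $X$ with $\dim X/A_p=\infty$. Then there is an invariant compactum $X'\subset X$ such that the action on $X'$ is free, $\dim X'=1$ and $\dim X'/A_p=\infty$.
\end{theorem}

The equality $\p X'/A_p=1$ now follows from (Y1). Theorem \ref{invariant} reduces the case $\dim Y=\infty$ of Levin's conjecture to $n=1$; we do not treat that case further here.

Cohomology is \v Cech cohomology, with integer coefficients unless indicated otherwise. For $U$ open in $Y$ we write $H^*_c(U)=H^*(Y,Y\setminus U)$. We identify $\z_{p^k}$ with the group $G_k$ of $p^k$-th roots of unity, so that $A_p=\varprojlim G_k$ under the $p$-th power maps. A {\em $G_k$-covering} is a principal one.

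\section{Proof of Theorem \ref{two}}

We construct the orbit space as an inverse limit of $3$-dimensional polyhedra carrying compatible $3$-cycles with coefficients in $\zi$. Each step modifies a polyhedron along two disjoint graphs. The first modification solves an extension problem in the covering space. It uses the mapping cylinder of a covering of the circle, as in Kolmogorov's example \cite{kolmogorov} and in \cite[Section 2]{levin}. The second modification makes it possible to lift the given $G_k$-covering to a larger cyclic group. It preserves the cycle because the first homology of a graph with coefficients in $\zi$ is divisible. The use of circle bundles, and of cycles whose order grows along the inverse sequence, is borrowed from \cite{levin}.

Let $D$ be the unit disk and let $t$ be a power of $p$. We need two polyhedra containing $\partial D=S^1$.
\begin{itemize}
\item $\Omega$ is the mapping cylinder of the $t$-fold covering $\partial D\to S^1$. Collapsing the target circle to a point gives a map $\Omega\to D$. The retraction $v:\Omega\to S^1$ onto the target circle satisfies $v(e)=e^t$ for $e\in\partial D$.
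\item $\Theta$ is obtained by attaching a $2$-cell to $\partial D$ along the $t$-fold covering. The $t$-th power map on this cell gives a map $\Theta\to D$.
\end{itemize}
Both maps to $D$ are the identity on $\partial D$ and send the complement of $\partial D$ into $\inter D$.

We use the standard fact that a simplicial map is PL trivial over the interior of each simplex. In particular, let $F$ be a simplicial map from a compact polyhedron of dimension $\leq3$ to a surface, and let $D$ be a PL disk in the interior of a $2$-simplex. Then $F^{-1}(D)=Q\times D$, where $Q$ is a finite graph (possibly empty) and $F$ is the projection. Such disks will be identified with the unit disk.

A {\em stage of level $k$} is a triple $(M,\tilde M,z)$ consisting of a compact polyhedron $M$ with $\dim M\leq3$, a $G_k$-covering $\tilde M\to M$, and a class $z\in H_3(M;\zi)$. A {\em refinement} of it is a stage $(M',\tilde M',z')$ of level $l>k$ with a map $\mu:M'\to M$ and a lift $\tilde\mu:\tilde M'\to\tilde M$, such that $\mu_*z'=z$ and $\tilde\mu$ is equivariant with respect to $G_l\to G_k$.

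\begin{proposition}\label{step}
Let $(M,\tilde M,z)$ be a stage and $f:B\to S^1$ a map of a closed set $B\subset\tilde M$. There is a refinement for which $f\circ\tilde\mu:\tilde\mu^{-1}(B)\to S^1$ extends over $\tilde M'$.
\end{proposition}

\noindent{\bf Proof.} Let $k$ be the level. Choose $t=p^s$ with $s\geq1$ and $tz=0$, and put $l=k+s$.

\medskip
{\em The first graph.} Choose $F:\tilde M\to\re^2$, linear on the simplexes of a triangulation lifted from $M$, such that $|F-f|<1/4$ on $B$ and the images of the vertices are in general position. For $g\in G_k\setminus\{1\}$ every simplex is disjoint from its $g$-translate. Hence the map $x\mapsto(F(x),F(gx))\in\re^4$ omits the origin, since $\dim\tilde M\leq3$.

We can therefore choose a small disk $D$, within distance $1/4$ of the origin, such that $F^{-1}(D)=Q\times D$ as above and the translates of $F^{-1}(D)$ are pairwise disjoint. This set projects homeomorphically onto a set $N=Q\times D\subset M$, with $Q\times\inter D$ open in $M$. It defines a distinguished section of $\tilde M$ over $N$.

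\medskip
{\em The second graph.} The distinguished section trivializes the circle bundle $\tilde M\times_{G_k}S^1$ over $N$. Since $\dim M\leq3$, the bundle and this trivialization are induced from the Hopf bundle by a simplicial map $h:(M,N)\to(S^2,*)$. Take a disk $D'$ in the interior of a $2$-simplex of $S^2$. Then $h^{-1}(D')=Q'\times D'$ is disjoint from $N$.

The Hopf bundle is trivial over $S^2\setminus\inter D'$. So over $M_1=M\setminus(Q'\times\inter D')$ our circle bundle has a section extending the given one. Equivalently, there is an equivariant map $\eta:\tilde M|_{M_1}\to S^1$ equal to $1$ on the distinguished section. The map $\eta^{p^k}$ descends to a map $w:M_1\to S^1$, and
$$\tilde M|_{M_1}=\{(x,\eta):\eta^{p^k}=w(x)\},\qquad w|_N=1.$$
The covering is trivial over each disk $\{y\}\times D'$. Hence the degree of $w$ on each circle $\{y\}\times\partial D'$ is divisible by $p^k$.

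\medskip
{\em The new polyhedron and its covering.} Let $L=M_1\setminus(Q\times\inter D)$ and
$$M'=L\cup(Q\times\Omega)\cup(Q'\times\Theta),$$
glued along $Q\times\partial D$ and $Q'\times\partial D'$. The maps $\Omega\to D$ and $\Theta\to D'$ define $\mu:M'\to M$.

Over $L$ put $\tilde M'=\{(x,\zeta):\zeta^{p^l}=w(x)\}$ and $\tilde\mu(x,\zeta)=(x,\zeta^t)$. The monodromy of this covering along $\{y\}\times\partial D'$ has order dividing $t$. Hence the covering extends over $Q'\times\Theta$. The inclusion $Q'\times\partial D'\subset Q'\times\Theta$ is bijective on components and surjective on their fundamental groups, so $\tilde\mu$ extends as well.

Over $Q\times\Omega$, regard $v$ as a function of the second coordinate and put
$$\tilde M'=\{(x,\xi):\xi^{p^l}=v(x)^{p^k}\},\qquad
\tilde\mu(x,\xi)=(\mu(x),\xi^t/v(x))\in N\times G_k.$$
Let $e:Q\times\partial D\to S^1$ be the projection. On $Q\times\partial D$ we have $w=1$ and $v=e^t$. So the formula $\xi=e\zeta$ glues the two $G_l$-coverings, compatibly with $\tilde\mu$.

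\medskip
{\em The extension.} Let $P=(F\circ\tilde\mu)^{-1}(D)$, and let $P_0$ be the part of $P$ over $Q\times\partial D$. On $P_0$ the map $F\circ\tilde\mu$ equals $e=\xi/\zeta$, and $\zeta$ is locally constant. Since $\xi$ is defined on all of $P$, the map $e$ extends to a map $P\to\partial D$.

Replace $F\circ\tilde\mu$ on $P$ by this extension. The resulting map $\tilde M'\to\re^2$ misses $\inter D$ and is unchanged on $\tilde\mu^{-1}(B)$. Radial projection from a point of $\inter D$ gives a map $\tilde M'\to S^1$ whose restriction to $\tilde\mu^{-1}(B)$ is homotopic to $f\circ\tilde\mu$. Hence $f\circ\tilde\mu$ extends.

\medskip
{\em The cycle.} All coefficients here are $\zi$. We have
$$H_3(M,L)=H_1(Q)\oplus H_1(Q').$$
The chain complex of $(\Omega,\partial D)$ is equivalent to $\z\xrightarrow{t}\z$ in degrees $2$ and $1$, and the generator in degree $2$ maps to the fundamental class of $(D,\partial D)$. Thus the image of $H_3(Q\times\Omega,Q\times\partial D)$ in $H_1(Q)$ consists of all elements annihilated by $t$.

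The pair $(\Theta,\partial D')$ has a single cell, which is mapped with degree $t$. Thus the image of $H_3(Q'\times\Theta,Q'\times\partial D')$ in $H_1(Q')$ is $tH_1(Q')$. This is all of $H_1(Q')$, which is a direct sum of copies of $\zi$.

Since $tz=0$, the image of $z$ in $H_3(M,L)$ lifts to $H_3(M',L)$. The lift has zero boundary in $H_2(L)$, so it comes from a class in $H_3(M')$. Correcting this class by an element of $H_3(L)$, we obtain $z'$ with $\mu_*z'=z$. $\black$

\bigskip
\noindent{\bf Proof of Theorem \ref{two}.} Start at level $0$ with $M_0=S^3$ and a nonzero $z_0\in H_3(S^3;\zi)$. We construct successive refinements $(M_i,\tilde M_i,z_i)$.

Once $\tilde M_i$ is defined, list countably many maps $f:B\to S^1$. Here $B$ runs over the subcomplexes of the iterated barycentric subdivisions of $\tilde M_i$, and $f$ runs over representatives of all homotopy classes. By a diagonal enumeration, arrange that Proposition \ref{step} is applied to the pull-back of each listed map at some later step.

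The group $A_p$ acts freely on $X=\varprojlim\tilde M_i$, and the orbit space is $Y=\varprojlim M_i$. By continuity of cohomology, every map of a closed subset of $X$ to $S^1$ is homotopic to the restriction of the pull-back of a listed map. Hence it extends over $X$, and $\dim X\leq1$.

The pull-back to $M_i$ of a generator of $H^3(S^3)$ pairs nontrivially with $z_i$ for every $i$. Therefore $H^3(Y)\neq0$ and $\dim Y=3$. Then $\dim X=1$ by (Y1). For general $n$ take $X\times[0,1]^{n-1}$, with the trivial action on the cube. $\black$

\section{Auxiliary constructions}

\subsection{Facts from dimension theory}

The {\em $q$-quadruple} of a function $D$ on $\sigma$ is
$$(r,a,b,c)=(D(\q),D(\z_q),D(\z_{q^\infty}),D(\z_{(q)})).$$
We use the following results. For (1)--(4) see \cite{survey,dl}.

\begin{enumerate}[label=(\arabic*)]
\item\label{bock} (Bockstein; Dranishnikov's realization theorem.) A bounded function $D:\sigma\to\{1,2,\dots\}$ is a dimension type if and only if every $q$-quadruple satisfies $b\leq a\leq b+1$ and either $r=a=b=c$ (the {\em regular} case) or $c=\max\{r,b+1\}$ (the {\em singular} case). For finite dimensional $Y$,
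$$\p Y=\max_{q\neq p}\dim_{\z_{(q)}}Y,\qquad \dim Y=\dim_\z Y=\max_q\dim_{\z_{(q)}}Y.$$
\item\label{union} If a compactum is a countable union of closed sets, its $\dim_G$ is the supremum of theirs.
\item\label{hur} For a map $f:X\to Y$ of compacta,
$$\dim_GX\leq\dim_GY+\sup_y\dim f^{-1}(y),\qquad \dim_GX\leq\dim Y+\sup_y\dim_Gf^{-1}(y).$$
\item\label{prod} If $\dim_{\z_p}W=\dim_{\zi}W$, then $\dim_{\zi}(Y\times W)=\dim_{\zi}Y+\dim_{\zi}W$ for every compactum $Y$.
\item\label{ext} (Dranishnikov; see \cite[Section 4, (1)--(3)]{levin}.) If the Moore space $M(\z_p,j)$ is an absolute extensor for a compactum $W$, then $\dim_{\z_p}W\leq j$. The converse holds if $j\geq2$ and $\dim W<\infty$. If a join $K_1*K_2$ of countable complexes is an absolute extensor for $W$, then $W=W_1\cup W_2$, where $W_1$ is $\sigma$-compact and $K_i$ is an absolute extensor for $W_i$.
\item\label{generic} (Hurewicz \cite{hurewicz}.) For a compactum of dimension $\leq j$, the light maps to $\re^j$ are residual among all maps. So are the maps to $\re^{j+1}$ whose fibers have at most $j+1$ points.
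\end{enumerate}

By \ref{bock}, we always have $r,a\leq c$, and $c=b+1$ whenever $b>r$ or $c>r$.

For a quadruple allowed by \ref{bock}, let $[r,a,b,c]$ denote the dimension type whose $p$-quadruple is $(r,a,b,c)$ and whose $q$-quadruples for $q\neq p$ are $(r,1,1,r)$. This type is $\leq D$ exactly when $(r,a,b,c)$ is coordinatewise at most the $p$-quadruple of $D$.

\begin{lemma}\label{hopf}
Let $\dim Y\leq m$, let $U\subset Y$ be open, and let $\alpha\in H^m_c(U)$ and $\epsilon>0$. There are a set $N\subset U$, which is a finite disjoint union of compacta of diameter $<\epsilon$, and a map $f:N\to I^m$ with the following property. The set $V=f^{-1}(\inter I^m)$ is open in $Y$, and $\alpha$ is the image of $f^*\iota\in H^m_c(V)$, where $\iota$ generates $H^m(I^m,\partial I^m)$.
\end{lemma}

\noindent{\bf Proof.} By Hopf's theorem, $\alpha$ is represented by a map $(Y,Y\setminus U)\to(S^m,*)$. By \ref{generic} we may assume that the preimage of the point opposite to $*$ has dimension $\leq0$. Let $N$ be the preimage of a sufficiently small cube around that point. $\black$

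\subsection{Resolutions defined by maps to the circle}

Given maps $w_0,w_1,\dots:Y\to S^1$, put
$$X_k=\{(y,\zeta_0,\dots,\zeta_k):\ \zeta_0=1,\ \ \zeta_{i+1}^p=\zeta_iw_i(y)\text{ for }i<k\}.$$
This is a $G_k$-covering of $Y$, where $g$ multiplies $\zeta_i$ by $g^{p^{k-i}}$. Hence $Y$ is $p$-resolvable by $X=\varprojlim X_k$. Coverings induced by maps to the circle are used for a similar purpose in \cite{levin,levin-abelian}.

\begin{lemma}\label{tower}
Let $\dim Y\leq m$, and let $G$ be $\z$ or $\z_p$. Suppose that for every open $U\subset Y$, every $\alpha\in H^m_c(U;G)$ and every $\epsilon>0$ there are
\begin{itemize}
\item a finite disjoint union $N\subset Y$ of compacta of diameter $<\epsilon$,
\item a set $V\subset U\cap N$ open in $Y$, and a class $\alpha'\in H^m_c(V;G)$ with image $\alpha$,
\item a map $w:Y\to S^1$ and an integer $s\geq1$,
\end{itemize}
such that $\alpha'$ pulls back to zero under every finite covering $\tilde N\to N$ for which the class of $w$ is divisible by $p^s$ in $H^1(\tilde N)$. Then $Y$ is $p$-resolvable by a compactum $X$ with $\dim_GX\leq m-1$.
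\end{lemma}

\noindent{\bf Proof.} There are countably many pairs $(U,\alpha)$ in which $U$ is a finite union of members of a fixed countable base. We treat them in turn.

Suppose that $w_0,\dots,w_{k-1}$ have been chosen. Take $\epsilon$ so small that $\zeta_k:X_k\to S^1$ is null-homotopic over every compactum in $Y$ of diameter $<\epsilon$. Apply the hypothesis to the next pair. Put $w_k=w$ and $w_i=1$ for $k<i<k+s$. Then $\zeta_{k+s}^{p^s}=\zeta_kw$ on $X_{k+s}$, and $\zeta_k$ is null-homotopic over $N$. So $\alpha$ pulls back to zero in $X_{k+s}$. By continuity, every class in $H^m_c(U;G)$, for every open $U\subset Y$, dies in some $X_k$.

Now let $O\subset X$ be open. A class in $H^m_c(O;G)$ comes from an open subset of some $X_k$. Since $\dim X_k\leq m$, the Mayer--Vietoris sequence expresses it as a finite sum of classes coming from open sets $O'\subset X_k$, each of which is a sheet over an evenly covered open set $U\subset Y$. A class in $H^m_c(O';G)$ is the component on this sheet of the pull-back of a class in $H^m_c(U;G)$. Hence it dies at a later level. Thus $H^m_c(O;G)=0$. $\black$

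\begin{proposition}\label{rational}
If $\dim_\q Y=1$ and $\p Y<\dim Y=m<\infty$, then $\rho(Y)\leq m-1$.
\end{proposition}

\noindent{\bf Proof.} We verify the hypothesis of Lemma \ref{tower} for $G=\z$. Take $N$, $V$, $f$ and $\alpha'=f^*\iota$ from Lemma \ref{hopf}. Since $\p Y<m$, the order of $\alpha'$ is a power of $p$.

Write $I^m=D\times I^{m-2}$, $f=(f_1,f_2)$ and $B=f_1^{-1}(\partial D)$. Let $\beta\in H^1(B)$ be the class of $f_1|_B$. Then $\alpha'$ is the cup product of $\delta\beta\in H^2(N,B)$ with a class pulled back by $f_2$.

The group $H^2(Y,B)$ is torsion because $\dim_\q Y=1$. So for some $s\geq1$ and some $u$ prime to $p$, the class $p^su\beta$ is the restriction of the class of a map $w:Y\to S^1$.

Suppose that the class of $w$ equals $p^s\gamma$ on a finite covering $\tilde N$, and let $\tilde B$ be the preimage of $B$. As $H^1(\tilde B)$ is torsion free, $\gamma$ restricts to $u\beta$ on $\tilde B$. Thus $u\delta\beta$, and with it $u\alpha'$, vanishes on the covering. Since $u$ is prime to $p$, so does $\alpha'$.

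We obtain $X$ with $\dim_\z X\leq m-1$. As $X$ is finite dimensional, $\dim X\leq m-1$. $\black$

\begin{proposition}\label{tori}
There is a compactum $Y$ with $\dim Y=\dim_{\zi}Y=2$ which is $p$-resolvable by a compactum $X$ with $\dim_{\z_p}X\leq1$.
\end{proposition}

\noindent{\bf Proof.} We use the orientable Pontrjagin surface. Let $M_0=S^2$. Obtain $M_{i+1}$ from a fine triangulation of $M_i$ by replacing each triangle $\Delta$ with a torus with one hole, $T_\Delta$. The bonding map collapses a wedge of two circles in each $T_\Delta$; it has degree one and connected fibers. Choose the triangulations so that the diameters of the preimages of triangles in $Y=\varprojlim M_i$ tend to zero. Then $H^2(Y;\zi)\neq0$.

A class $\alpha\in H^2_c(U;\z_p)$ comes from an open subset of some $M_i$, and it involves finitely many components of that subset. For large $j$, choose one triangle of $M_j$ in the preimage of each of these components. Let $N\subset Y$ be the preimage of these triangles and $V$ the preimage of their interiors. Then $\alpha$ is the image of a class $\alpha'$ pulled back from $\bigoplus H^2(T_\Delta,\partial T_\Delta;\z_p)$.

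Let $w:M_{j+1}\to S^1$ be constant outside the chosen $T_\Delta$ and represent a primitive class on each of them. Then $\alpha'$ is the cup product of the class of $w$ with a relative class with coefficients in $\z_p$. So Lemma \ref{tower} applies with $s=1$. $\black$

\subsection{Fiber products}

\begin{lemma}\label{fiber}
Let an $m$-dimensional compactum $Y_0$ be $p$-resolvable by $X_0$. Let $W$ be a finite dimensional compactum with $\dim_{\z_p}W=\dim_{\zi}W$, and let $h:W\to\re^m$ be a map. There is a finite dimensional compactum $Y$, $p$-resolvable by a compactum $X$, such that
\begin{enumerate}[label=(\roman*)]
\item $d_X\leq d_Y\leq d_W$;
\item $X$ admits a map to $X_0$ whose fibers embed in fibers of $h$;
\item $\dim_{\zi}Y\geq\dim_{\zi}Y_0+\dim_{\zi}W-m$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Take a light map $g:Y_0\to\re^m$. By \ref{hur} and \ref{prod}, some fiber $Y$ of the map
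$$Y_0\times W\to\re^m,\qquad(y,x)\mapsto g(y)-h(x),$$
satisfies (iii). Let $X$ be the preimage of $Y$ in $X_0\times W$. The projection $Y\to W$ is light, which gives (i). The projection $X\to X_0$ gives (ii). $\black$

\medskip
If $m\leq\dim W$, we can choose $h$ with fibers of dimension $\leq\dim W-m$, by composing a light map to $\re^{\dim W}$ with a projection. We also need a cohomological version.

\begin{lemma}\label{modp}
Let $W$ be a finite dimensional compactum with $\dim_{\z_p}W\leq n+2$, where $n\geq2$. There is a map $h:W\to\re^3$ whose fibers have $\dim_{\z_p}\leq n-1$.
\end{lemma}

\noindent{\bf Proof.} We have $M(\z_p,n+2)\simeq S^2*M(\z_p,n-1)$. By \ref{ext}, $W=W_1\cup W_2$, where $W_1$ is $\sigma$-compact, $\dim W_1\leq2$, and compact subsets of $W_2$ have $\dim_{\z_p}\leq n-1$.

Write $W_1$ as an increasing union of compacta. By \ref{generic} and the Baire theorem, there is a map $h:W\to\re^3$ each of whose fibers meets $W_1$ in at most three points. The rest of the fiber is a $\sigma$-compact subset of $W_2$, so \ref{union} applies. $\black$

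\section{Proof of Theorem \ref{types}}

Four families of examples suffice.

\begin{proposition}\label{blocks}
For every $n\geq1$ there are free actions of $A_p$ on compacta $X$, with finite dimensional orbit spaces $Y$, having the following properties.
\begin{enumerate}[label=(\alph*)]
\item $d_Y$ is either prescribed one of $[1,n+1,n,n+1]$ and $[1,n,n,n+1]$, and $d_X\leq D$ for every dimension type $D$ with $D(\z_p)\geq n$.
\item $d_X\leq[n,n,n,n]$ and $d_Y\leq[n,n+1,n+1,n+2]$.
\item $d_X\leq[1,n,n,n+1]$ and $d_Y\leq[1,n+1,n+1,n+2]$.
\item $d_X\leq[n+1,n,n,n+1]$ and $d_Y\leq[n+1,n+1,n+1,n+1]$.
\end{enumerate}
Moreover, $\dim_{\zi}Y=n+1$ in (b), (c) and (d), and $\dim_{\z_{(p)}}Y=n+2$ in (b) and (c).
\end{proposition}

\noindent{\bf Proof.} (a) Take any finite dimensional $Y$ of the prescribed type. Proposition \ref{rational} gives $X$ with $\dim X\leq n$ and $\p X=1$. If $n=1$ there is nothing more to check. If $n\geq2$, then \ref{bock} gives $d_X\leq[1,n,n-1,n]\leq D$.

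\medskip
For (b) and (c), let $(X_0,Y_0)$ be the example of Theorem \ref{two} with $\dim X_0=1$ and $\dim Y_0=3$. By Yang's relations and \ref{bock}, $d_{Y_0}=[1,2,2,3]$.

(b) Apply Lemma \ref{fiber} with $d_W=[n+2,n+2,n+2,n+2]$ and a map $h:W\to\re^3$ with fibers of dimension $\leq n-1$. Then $\dim X\leq n$ by \ref{hur}, and $\dim_{\zi}Y\geq n+1$. Together with $d_X\leq d_W$, this gives the bound on $d_X$. The bound on $d_Y$ follows from Yang's relations and \ref{bock}.

(c) For $n=1$ take $(X_0,Y_0)$ itself. For $n\geq2$ apply Lemma \ref{fiber} with $d_W=[1,n+2,n+2,n+3]$ and the map $h$ of Lemma \ref{modp}. Then $\p X=1$, $\dim_{\z_p}X\leq1+(n-1)=n$ by \ref{hur}, and $\dim_{\zi}Y\geq n+1$. The two bounds follow from \ref{bock} and Yang's relations.

In both (b) and (c) we have $\dim_{\zi}Y=n+1>\dim_\q Y$. Hence $\dim_{\z_{(p)}}Y=n+2$.

\medskip
(d) Apply Lemma \ref{fiber} to the example of Proposition \ref{tori}, with $d_W=[n+1,n+1,n+1,n+1]$ and a map $h:W\to\re^2$ with fibers of dimension $\leq n-1$. Then $d_X\leq d_Y\leq d_W$ and $\dim_{\zi}Y\geq n+1$. By \ref{hur}, $\dim_{\z_p}X\leq n$. $\black$

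\bigskip
\noindent{\bf Proof of Theorem \ref{types}.} Only sufficiency needs proof. Let $(r,a,b,c)$ and $(r,a',b',c')$ be the $p$-quadruples of $D$ and $E$.

Call a free action {\em admissible} if its orbit space is finite dimensional, $d_X\leq D$ and $d_Y\leq E$. Finite disjoint unions of admissible actions are admissible. For a finite dimensional $W$ of type $D$, the action on $W\times A_p$ is admissible and has $d_X=d_Y=D$. So it suffices to find, for each $G$ with $E(G)>D(G)$, an admissible action with $d_Y(G)=E(G)$. By (Y1) there are three cases. The examples below are those of Proposition \ref{blocks}.

\medskip
{\em Case $G=\z_p$.} Here $a'=a+1$, so $b'\geq a$ and $c'\geq a+1$. Use (a) with $n=a$ and $d_Y=[1,a+1,a,a+1]$.

\medskip
{\em Case $G=\zi$.} Put $n=b$, so that $b'=n+1$ and $a'\geq n+1$.
\begin{itemize}
\item If $D$ is regular at $p$, then $r=n<b'$ and $c'=n+2$. Use (b).
\item If $D$ and $E$ are both singular at $p$, then $c\geq n+1$ and $c'\geq n+2$. Use (c).
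\item If $D$ is singular and $E$ is regular at $p$, then $r=a'=b'=c'=c=n+1$. Use (d).
\end{itemize}

{\em Case $G=\z_{(p)}$.} Here $c'>c\geq r$, so $E$ is singular at $p$ and $c'=b'+1$. If $b'=b+1$, the example (b) or (c) from the previous case has $\dim_{\z_{(p)}}Y=c'$. If $b'=b$, use (a) with $n=b$ and $d_Y=[1,b,b,b+1]$. $\black$

\section{Proof of Theorem \ref{rho}}

The last ingredient is a way to obstruct all dimension-lowering resolutions without changing the dimension type.

\begin{proposition}\label{embed}
Every finite dimensional compactum $Y_0$ with $d_{Y_0}\geq[2,2,2,2]$ embeds in a finite dimensional compactum $Y$ of the same type such that every compactum which $p$-resolves $Y$ contains a copy of $Y_0$.
\end{proposition}

\noindent{\bf Proof.} Let $W$ be a $2$-dimensional compactum of type $[2,2,2,2]$. For some open $U\subset W$,
$$H^2_c(U)\otimes\zi=H^2_c(U;\zi)\neq0.$$
Lemma \ref{hopf} gives a compactum $N\subset W$ and a map $f:N\to\Delta$ to a triangle such that $\gamma=f^*\iota$ satisfies $\gamma\otimes x\neq0$ for some $x\in\zi$. Let $\Pi$ be obtained by attaching $N$ to $\partial\Delta$ along $f|_{f^{-1}(\partial\Delta)}$. Then $f$ induces a map $\Pi\to\Delta$ which is the identity on $\partial\Delta$. The class $\gamma\in H^2(\Pi,\partial\Delta)$ is the coboundary of a generator of $H^1(\partial\Delta)$. By \ref{union}, $d_\Pi\leq[2,2,2,2]$.

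Embed $Y_0$ in a sphere $S^l$ with $l\geq2$. Triangulate the complement so that the diameters of the simplexes tend to zero near $Y_0$. Let $L^i$ be the union of $Y_0$ and the $i$-skeleton. Since $H^j(S^l,L^i;G)=0$ for $j\leq i$, the compactum $L^1$ is connected and $H^1(L^2;G)=0$ for every $G$.

Replace the triangles of $L^2$ one after another by copies of $\Pi$, and let $Y$ be the inverse limit. It is the union of $L^1$ and countably many copies of $\Pi$. So it is finite dimensional, and $d_Y=d_{Y_0}$ by \ref{union}.

Let $X$ be a compactum which $p$-resolves $Y$. The coverings $X/p^kA_p\to Y$ define compatible classes $u_k\in H^1(Y;\z_{p^k})$. Their values on the boundary of a given triangle form an element $\lambda\in A_p$. Since $u_k$ is defined on the corresponding copy of $\Pi$, we have
$$\gamma\otimes(\lambda/p^k)=0\quad\text{in }H^2(\Pi,\partial\Delta)\otimes\zi\quad\text{for all }k.$$
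If $\lambda\neq0$, the elements $\lambda/p^k$ generate $\zi$, contrary to the choice of $\gamma$. Hence $\lambda=0$ for every triangle.

It follows that $u_k|_{L^1}$ has zero coboundary in $H^2(L^2,L^1;\z_{p^k})=\bigoplus_\Delta\z_{p^k}$. So it extends over $L^2$ and is zero. All the coverings $X/p^kA_p$ are therefore trivial over the connected set $L^1$. Their sections through the images of one point of $X$ over $L^1$ are compatible, and they give an embedding of $L^1\supset Y_0$ in $X$. $\black$

\bigskip
\noindent{\bf Proof of Theorem \ref{rho}.} By (Y1), $m_0\leq\rho(Y)\leq m$ for every $Y$ under consideration. This settles the case $m_0=m$.

Let $m_0<m$. By \ref{bock}, the $p$-quadruple of $E$ is $(r,a,m-1,m)$, with $r\leq m_0$ and $a\in\{m-1,m\}$. If $X$ $p$-resolves $Y$, then $\dim X\geq\dim_{\zi}X\geq m-2$ by (Y2). So $R\subset\{m-2,m-1,m\}$. Let $D$ be the dimension type that agrees with $E$ away from $p$ and has $p$-quadruple $(r,r,r,r)$. Finite dimensional compacta of type $D$ have dimension $m_0$.

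\medskip
(i) Suppose that $\dim X=m-2$. Then $\dim_{\zi}X=\dim_{\z_{(p)}}X=m-2$, so $d_X$ is regular at $p$. Yang's relations give $r=m_0=m-2$ and $a=m-1$. Conversely, under these equalities the pair $(D,E)$ satisfies (Y1) and (Y2). Theorem \ref{types} then gives $m-2\in R$.

\medskip
(ii) Let $Y_1$ be a finite dimensional compactum of type $[1,a,m-1,m]$. If $m=3$ and $a=2$, take the compactum of Theorem \ref{levin}(c). Proposition \ref{rational} gives $\rho(Y_1)\leq m-1$. Equality holds by the choice of $Y_1$ in that special case, and by (i) in all other cases. The disjoint union of $Y_1$ and a finite dimensional compactum of type $D$ has type $E$ and $\rho=m-1$.

\medskip
(iii) If $r=1$, then $m\notin R$ by Proposition \ref{rational}. If $r\geq2$, then $m\geq3$ and $E\geq[2,2,2,2]$. Proposition \ref{embed} gives a compactum of type $E$ with $\rho=m$. $\black$

\section{Proof of Theorem \ref{invariant}}

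A continuum is {\em hereditarily indecomposable} if any two of its subcontinua that meet are nested. The proof combines general position in $X$ with a rigidity property of continua lying over a hereditarily indecomposable one.

\begin{lemma}\label{sparse}
Let $A_p$ act freely on a finite dimensional compactum $X$. Any two disjoint closed subsets of $X$ are separated by a closed set which contains no orbit of an open subgroup of $A_p$.
\end{lemma}

\noindent{\bf Proof.} Let $n=\dim X$. For each $j$ choose distinct $g_0,\dots,g_n\in p^jA_p$. Cover $X$ by finitely many closed sets $V$ for which $g_0V,\dots,g_nV$ are pairwise disjoint. Consider the functions $\varphi\in C(X,\re)$ such that
$$(\varphi(g_0x),\dots,\varphi(g_nx))\neq0\quad\text{for all }x\in V.$$
They form an open set. This set is dense, because $\dim V\leq n$ and $\varphi$ can be perturbed independently on the sets $g_iV$.

By the Baire theorem, some $\varphi$ satisfies these conditions for all $j$ and $V$, and is negative on one of the given sets and positive on the other. Take $\varphi^{-1}(0)$. $\black$

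\begin{lemma}\label{rigid}
Let $A_p$ act freely on a compactum $X$, and let $C\subset X$ be a continuum whose image $K\subset X/A_p$ is hereditarily indecomposable. Then either $C\to K$ is one-to-one, or $C$ contains an orbit of an open subgroup of $A_p$.
\end{lemma}

\noindent{\bf Proof.} Let $C_k$ be the image of $C$ in $X_k=X/p^kA_p$. If every $X_k$ is trivial over $K$, then every $C_k$ lies in one sheet, and $C\to K$ is one-to-one. So assume that $X_{j+1}$ is nontrivial over $K$ for some $j$. For $y\in K$ let $\nu_k(y)$ be the number of points of $C_k$ over $y$. This function is upper semicontinuous.

We first show that $\nu_k$ is constant on every proper subcontinuum $L\subset K$ over which $X_k$ is trivial. The argument is that of Cook's confluence theorem \cite{cook}. Let $J$ be a component of the preimage of $L$ in $C_k$. Since $J\neq C_k$, it is the intersection of a decreasing sequence of strictly larger subcontinua of $C_k$. The image of each of them meets $L$ and is not contained in $L$, so it contains $L$. Hence $J$ maps onto $L$, and $J$ is a whole sheet. This proves the claim.

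Now choose continua $K\supset K_j\supset K_{j+1}\supset\cdots$ such that $K_k$ is minimal among the continua over which $X_{k+1}$ is nontrivial. This can be done inductively, since $X_{k+2}$ is nontrivial wherever $X_{k+1}$ is. Minimal continua exist by Zorn's lemma, because a finite covering that is trivial over a compactum is trivial over a neighborhood of it.

By the claim, $\nu_{k+1}$ is constant on every proper subcontinuum of $K_k$, and hence on every composant. Composants are dense, and the set where $\nu_{k+1}|_{K_k}$ attains its maximum is closed. Therefore $\nu_{k+1}$ is constant on $K_k$.

A closed subset of a finite covering with fibers of constant cardinality is also open. So the part of $C_{k+1}$ over $K_k$ is a union of components of $X_{k+1}|_{K_k}$. This covering is nontrivial, so each component has a nontrivial stabilizer in the cyclic $p$-group $A_p/p^{k+1}A_p$. Every nontrivial subgroup contains $p^kA_p/p^{k+1}A_p$. Thus the part of $C_{k+1}$ over $K_k$ is invariant under $p^kA_p$.

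Take $y\in\bigcap_kK_k$, and let $S\neq\emptyset$ be the fiber of $C$ over $y$. We have shown that
$$(p^kA_p)S\subset(p^{k+1}A_p)S\quad\text{for all }k\geq j.$$
Hence $(p^jA_p)S\subset\bigcap_k(p^kA_p)S=S$, since $S$ is closed. $\black$

\bigskip
\noindent{\bf Proof of Theorem \ref{invariant}.} By Theorem \ref{levin}(a) we may assume that the action is free. By Yang's relations, $Y=X/A_p$ has finite integral cohomological dimension. By results of Ancel and Pol (see \cite[Section 4, (6)]{levin}), $Y$ then contains an infinite dimensional compactum with no closed subsets of finite positive dimension. By Bing's theorem \cite{bing}, every compactum of dimension $\geq2$ contains a nondegenerate hereditarily indecomposable continuum. So there is such a continuum $Y'\subset Y$ all of whose nondegenerate subcontinua are infinite dimensional.

Let $X'$ be the preimage of $Y'$. Given two disjoint closed subsets of $X'$, separate them by a set $P$ as in Lemma \ref{sparse}. Suppose that $P$ contains a nondegenerate continuum $C$. By Lemma \ref{rigid}, $C$ maps homeomorphically onto a subcontinuum of $Y'$. This is impossible, because $C$ is finite dimensional. Hence $\dim P\leq0$, and so $\dim X'\leq1$. Finally, $\dim X'\neq0$ by (Y1), since $\dim Y'=\infty$. $\black$

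\begin{thebibliography}{99}

\bibitem{bing} R. H. Bing, Higher-dimensional hereditarily indecomposable continua, Trans. Amer. Math. Soc. 71 (1951), 267--273.

\bibitem{cook} H. Cook, Continua which admit only the identity mapping onto non-degenerate subcontinua, Fund. Math. 60 (1967), 241--249.

\bibitem{survey} A. N. Dranishnikov, Cohomological dimension theory of compact metric spaces, Topology Atlas Invited Contributions 6 (2001); arXiv:math/0501523.

\bibitem{dl} A. Dranishnikov and M. Levin, Dimension of the product and classical formulae of dimension theory, arXiv:1112.1974.

\bibitem{hurewicz} W. Hurewicz, \"Uber Abbildungen von endlichdimensionalen R\"aumen auf Teilmengen Cartesischer R\"aume, Sitzungsber. Preuss. Akad. Wiss. (1933), 754--768.

\bibitem{kolmogorov} A. Kolmogoroff, \"Uber offene Abbildungen, Ann. of Math. 38 (1937), 36--38.

\bibitem{levin} M. Levin, Resolving compacta by free $p$-adic actions, Fund. Math. 255 (2021), 181--207. Section numbers refer to arXiv:1909.12648.

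\bibitem{levin-two} M. Levin, On $p$-adic actions raising dimension by $2$, arXiv:1910.01476.

\bibitem{levin-abelian} M. Levin, On actions of abelian Cantor groups, arXiv:1910.00606.

\bibitem{hs} OpenAI, The Hilbert--Smith conjecture in every finite dimension, preprint, 2026, github.com/openai/math.

\bibitem{rw} F. Raymond and R. F. Williams, Examples of $p$-adic transformation groups, Ann. of Math. 78 (1963), 92--106.

\bibitem{yang} C.-T. Yang, $p$-adic transformation groups, Michigan Math. J. 7 (1960), 201--218.

\end{thebibliography}

\end{document}
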